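\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title{The Sharp Erd\H{o}s--Falconer Exponent for Almost Half of the Distances in Even Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n$ be even, let $Q$ be a non-degenerate quadratic form on $\F_q^n$, and put $\Delta_Q(E)=\{Q(x-y):x,y\in E\}$. Zhang proved that, for fixed $0<\alpha<\frac12$ and large odd $q$, every set with at least $C_\alpha q^{\frac n2+\frac13}$ points satisfies $|\Delta_Q(E)|>1+\alpha(q-1)$. We find the optimal form of this theorem. The same conclusion holds, in every characteristic, as soon as
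\[
|E|\ge C_\alpha q^{\frac n2+\frac15}.
\]
In every even dimension, this condition is sharp up to the constant for $\frac38<\alpha<\frac12$, and it does not suffice for any $\alpha>\frac12$. The proof rests on a bound, with leading constant $2$, for intersecting pairs in a family of many more than $q^2$ lines of $\PP^3(\F_q)$. Its main tools are the method of multiplicities, the Hodge index theorem and projective duality.
\end{abstract}

\section{Introduction}

How large must a set be in order to determine many distances? For finite subsets of the real plane this question of Erd\H{o}s was answered, up to a logarithmic factor, by Guth and Katz \cite{GK}. For compact subsets of $\mathbb R^n$, Falconer's conjecture \cite{Fal} says that Hausdorff dimension greater than $\frac n2$ forces a distance set of positive measure. See \cite{GIOW} for earlier progress and \cite{OAI} for a recently announced proof.

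We study the finite field version. Let $q$ be a prime power, and let $Q$ be a quadratic form on $\F_q^n$ that is non-degenerate, meaning that the bilinear form $Q(x+y)-Q(x)-Q(y)$ is non-degenerate. The distance set of $E\subset\F_q^n$ is
\[
\Delta_Q(E)=\{Q(x-y):\ x,y\in E\}.
\]
The earlier results recalled below concern odd $q$. Iosevich and Rudnev \cite{IR} showed that $|E|\ge Cq^{\frac{n+1}2}$ implies $|\Delta_Q(E)|\gg q$, and their exponent cannot be lowered for odd $n$ \cite{HIKR}. For $n=2m$, the Erd\H{o}s--Falconer conjecture predicts that $|E|\ge q^{m+\delta}$ implies $|\Delta_Q(E)|\ge c_\delta q$ for some $c_\delta>0$.

In the plane, the exponent $\frac43$ was obtained in \cite{CEHIK,BHIPR}. Using Delsarte's linear program, Zhang \cite{Z} proved in all even dimensions that, for each $\alpha<\frac12$, a set of $C_\alpha q^{m+\frac13}$ points determines more than $\alpha(q-1)$ nonzero distances. Ham and Tran \cite{HT} gave a two-set version, and Pham, Shen and Xue \cite{PSX} reduced all even dimensions to the plane. Over prime fields more is known. The planar exponent $\frac54$ is due to Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS}, and Pham, Shen, Tran and Xue \cite{PSTX} recently obtained a positive proportion of the distances from $p^m\log(2p)$ points.

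Over general finite fields the correct exponent depends on the proportion that one asks for. Murphy and Petridis \cite{MP} used a subfield to construct planar sets of $q^{4/3}$ points that miss a positive proportion of the distances. In this paper we determine the correct exponent in Zhang's theorem, keeping its full range of proportions.

\begin{theorem}\label{mainthm}
For every $0<\alpha<\frac12$ there are constants $C_\alpha$ and $q_\alpha$ with the following property. Let $q\ge q_\alpha$ be a prime power, let $m\ge1$, and let $Q$ be a non-degenerate quadratic form on $\F_q^{2m}$. If $E\subset\F_q^{2m}$ and $|E|\ge C_\alpha q^{m+\frac15}$, then
\[
|\Delta_Q(E)|>1+\alpha(q-1).
\]
\end{theorem}

The next theorem supplies matching examples. Its case $k=m=1$ is essentially the example of \cite{MP}.

\begin{theorem}\label{sharpthm}
Let $k,m\ge1$, let $q=p^{2k+1}$ with $p$ prime, and let $Q$ be a non-degenerate quadratic form on $\F_q^{2m}$. There is a set $E\subset\F_q^{2m}$ with
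\[
|E|=q^{m+\frac1{2k+1}},\qquad |\Delta_Q(E)|\le\bigl(c_k+O_k(p^{-1})\bigr)q.
\]
Here $c_k=\binom{2k}{k}4^{-k}$ if $Q$ has Witt index $m-1$. If $Q$ has Witt index $m$, then $c_k$ is the proportion of permutations of $2k$ objects that have an invariant set of size $k$. In particular, $c_1=\frac12$ in both cases, while $c_2=\frac38$ and $c_2=\frac5{12}$, respectively.
\end{theorem}

Let $\theta_m(\alpha)$ be the infimum of all $\theta$ such that $|E|\ge q^{m+\theta}$ implies $|\Delta_Q(E)|>1+\alpha(q-1)$, for all large $q$ and all non-degenerate $Q$ on $\F_q^{2m}$. The two theorems give the following.

\begin{corollary}
For every $m\ge1$,
\[
\theta_m(\alpha)=\tfrac15\quad\text{for }\tfrac38<\alpha<\tfrac12,
\qquad\qquad
\theta_m(\alpha)\ge\tfrac13\quad\text{for }\tfrac12<\alpha<1.
\]
\end{corollary}

Thus the exponent in Theorem~\ref{mainthm} cannot be lowered, and the bound $\frac12$ on $\alpha$ cannot be raised. This remains so if only the form $x_1^2+\dots+x_{2m}^2$ is considered. In the plane the exponent $\frac43$ becomes $\frac65$, and in dimension four $\frac73$ becomes $\frac{11}5$. Theorem~\ref{sharpthm} also disproves the Kloosterman anti-concentration conjecture of \cite{HT}, which is shown there to imply the threshold $C_{m,\alpha}q^m$ for every $\alpha<\frac12$.

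For $\alpha\le\frac38$ we obtain only $0<\theta_m(\alpha)\le\frac15$. The Erd\H{o}s--Falconer conjecture amounts to $\theta_m(\alpha)\to0$ as $\alpha\to0$. We do not prove that statement, and it gives no information about $\theta_m(\alpha)$ at a prescribed $\alpha$.

We now describe the proof. After reducing to the plane as in \cite{PSX}, we use the Elekes--Sharir correspondence \cite{ES,GK,BIP}, which turns equal distances into intersections among $N=|E|^2$ lines in three-space. Random lines would give about $N^2/q$ intersecting pairs. Much as heavy tubes are removed in \cite{GIOW}, we discard the few pairs of points of $E$ that span a rich line. We then show that, outside a small set of bad point--line flags, the remaining pairs number essentially at most $N^2/q$. By duality the same holds outside a small set of bad plane--line flags. The pairs that are bad in both senses are negligible once $|E|/q^{6/5}$ is large. The total is about $2N^2/q$, which yields the proportion $\frac12$. The count can be spoiled by one kind of surface that contains a positive proportion of the lines. When such a surface exists, we compare it with its images under rigid motions and find a large subset of $E$ for which duality is not needed.

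Section~\ref{pre} contains the reduction to the plane and the estimates for lines. Theorem~\ref{mainthm} is proved in Section~\ref{main}, and Theorem~\ref{sharpthm} in Section~\ref{sharp}.

\section{Preliminaries}\label{pre}

Implied constants are absolute unless a subscript indicates otherwise, and $t_+=\max\{t,0\}$.

We start with the extraction theorem of Pham, Shen and Xue \cite{PSX}. It is stated there for odd $q$, so we repeat the argument in a form that covers all $q$.

\begin{lemma}\label{lem-plane}
Let $Q$ be a non-degenerate form on $\F_q^{2m}$, and let $E\subset\F_q^{2m}$ be nonempty. There are a non-degenerate binary form $P$ and a set $A\subset\F_q^2$ with $\Delta_P(A)\subset\Delta_Q(E)$ and $|A|\ge\frac13\min\{|E|q^{1-m},q^2\}$.
\end{lemma}

\begin{proof}
Assume $m\ge2$. For a nontrivial additive character $\chi$, the matrix $(\chi(Q(x-y)))_{x,y}$ is $q^m$ times a unitary matrix. Averaging over all additive characters shows that at most $|E|^2/q+q^m|E|$ pairs in $E^2$ have $Q(x-y)=0$.

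Choose a uniformly random subspace $W$ of dimension $m-1$ on which $Q$ vanishes. The form has $(q^m\mp1)(q^{m-1}\pm1)$ nonzero zeros. By Witt's theorem they are equally likely to lie in $W$, so each does so with probability at most $q^{-m}$. Hence, for some $W$, at most $2|E|+|E|^2q^{-m-1}$ pairs in $E^2$ are congruent modulo $W$. By Cauchy--Schwarz, $E$ meets at least $\frac13\min\{|E|,q^{m+1}\}$ cosets of $W$. One of the $q^{m-1}$ cosets of $W^\perp$ contains at least a fraction $q^{1-m}$ of these. Finally, $Q$ induces a non-degenerate form on the plane $W^\perp/W$.
\end{proof}

In the rest of this section, points, lines and planes are those of $\PP^3(\F_q)$, whereas forms and surfaces are taken over $\overline{\F}_q$. A \emph{pencil} consists of the lines in a plane that pass through a given point of that plane. We write $\Av$ for the average over the $(q+1)(q^2+1)$ points. The \emph{counting function} $r(g)$ of a set of $n$ lines is the number of them through the point $g$, so $\Av r=n/(q^2+1)$. For a nonzero form $F$, let $\nu_F(g)$ be its multiplicity at $g$, and let $\nu_F(\ell)$ be its multiplicity at the generic point of the line $\ell$. We use the same notation for irreducible surfaces. A fraction $0/0$ is read as $0$.

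\begin{lemma}\label{lem-basic}
Let $F$ be a nonzero form of degree $e$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Av\nu_F\le e/q$.
\item $\sum_{g\in\ell}\nu_F(g)\le e+q\,\nu_F(\ell)$ for every line $\ell$.
\item If $F$ is irreducible, then $\sum_\ell\nu_F(\ell)(\nu_F(\ell)-1)\le e^2$. Distinct irreducible surfaces of degrees $e$ and $e'$ share at most $ee'$ lines.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the multiplicities of $F$ at the points of $\F_q^4$ sum to at most $eq^3$. The origin contributes $e$, so $\sum_g\nu_F(g)\le e(q^2+q+1)$. This gives (a).

For (b), take $\ell=\{x_2=x_3=0\}$ and $s=\nu_F(\ell)$. Write $F=\sum x_2^ix_3^jF_{ij}(x_0,x_1)$, and choose $F_{ij}\ne0$ with $i+j=s$. It has degree $e-s$ and vanishes at $g\in\ell$ to order at least $\nu_F(g)-s$. Thus $\sum_{g\in\ell}(\nu_F(g)-s)\le e-s$.

Part (c) is B\'ezout's theorem in a general plane over $\overline\F_q$. For the first assertion, apply it to $F$ and a nonzero partial derivative of $F$.
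\end{proof}

The next two lemmas bound counting functions without losing a constant factor in the main term. The first applies the method of multiplicities of \cite{DKSS} to lines that do not concentrate on surfaces; compare the Kakeya maximal estimate of \cite{EOT}.

\begin{lemma}\label{lem-mult}
Let $\cM$ be a set of $n$ lines with counting function $r$. Suppose that $\sum_{\ell\in\cM}\nu_F(\ell)\le D\deg F$ for every nonzero form $F$. Then
\[
(\Av r^{3/2})^{2/3}\le\frac{n+qD}{q^2+1}.
\]
\end{lemma}

\begin{proof}
Put $\sigma=\sum_gr(g)^{3/2}$, assume $\sigma>0$, and let $t\to\infty$ with $q$ fixed. Vanishing to order $s$ at a point imposes $\binom{s+2}3$ linear conditions. Hence there is a nonzero form $F$ of degree $d=(1+o(1))t\sigma^{1/3}$ with $\nu_F(g)\ge t\sqrt{r(g)}$ for all $g$. Summing Lemma~\ref{lem-basic}(b) over $\cM$ gives $t\sigma\le d(n+qD)$. Thus $\sigma^{2/3}\le n+qD$. The number of points is at least $(q^2+1)^{3/2}$, and the lemma follows.
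\end{proof}

The second lemma treats lines on one surface. Intersections of such lines were estimated through the arithmetic genus by Koll\'ar \cite{K}. We use the Hodge index theorem instead.

\begin{lemma}\label{lem-hodge}
Let $S$ be an irreducible surface of degree $e$, and put $\nu=\nu_S$. Let $\cM$ be a set of $n$ lines with $\nu(\ell)=1$ for all $\ell\in\cM$, and let $r$ be its counting function. Then
\[
\sum_g\Bigl(\frac{r(g)^2}{\nu(g)}+r(g)\nu(g)\Bigr)\le\frac{n^2}e+ne+2nq.
\]
\end{lemma}

\begin{proof}
Blow up $\PP^3$ at all its $\F_q$-points. Let $H$ be the hyperplane class, let $D_g$ be the exceptional divisors, and let $S'$ be the strict transform of $S$. By adjunction, the dualizing sheaf of $S'$ has class
\[
\omega=(e-4)H-\sum_g(\nu(g)-2)D_g.
\]
Let $Y$ be the minimal resolution of the normalization of $S'$, which exists in every characteristic \cite{Lip}. We use the same letters for pullbacks to $Y$. On $Y$, the classes $H$ and $D_g$ are mutually orthogonal, with $H^2=e$ and $D_g^2=-\nu(g)$.

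We have $K_Y=\omega-Z_1-Z_2$, where $Z_1\ge0$ is the strict transform of the conductor divisor and $Z_2$ is supported on the exceptional curves of the resolution. For each such curve $X$, minimality gives $K_Y\cdot X\ge0$, and hence $Z_2\cdot X\le0$. Since the exceptional curves have a negative definite intersection matrix, $Z_2\ge0$. Both $Z_1$ and $Z_2$ lie over the singular locus of $S'$.

For $\ell\in\cM$, the strict transform $\tilde\ell\subset Y$ is a smooth rational curve, and it is not a component of $Z_1+Z_2$. Therefore
\[
\tilde\ell^{\,2}=-2-K_Y\cdot\tilde\ell\ge-2-\omega\cdot\tilde\ell=\sum_{g\in\ell}\nu(g)-e-2q.
\]
Distinct curves have nonnegative intersection number, so $C=\sum_{\ell\in\cM}\tilde\ell$ satisfies $C^2\ge\sum_gr(g)\nu(g)-ne-2nq$. Also $C\cdot H=n$ and $C\cdot D_g=r(g)$. The class
\[
C-\frac neH+\sum_g\frac{r(g)}{\nu(g)}D_g
\]
is orthogonal to $H$, and $H^2>0$. By the Hodge index theorem \cite[Section~V.1]{Har}, its square is at most zero. This square equals $C^2-n^2/e+\sum_gr(g)^2/\nu(g)$, and the lemma follows.
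\end{proof}

Together, the two lemmas describe an arbitrary large set of lines. Up to a small error, its counting function is bounded by a constant plus a weighted sum of multiplicity functions of surfaces.

\begin{proposition}\label{prop-model}
Let $0<\eps<1$, let $\cL$ be a set of $N\ge q^2+1$ lines, and put $\mu=N/(q^2+1)$. There are distinct irreducible surfaces $S_1,\dots,S_J$, where $J\ge0$, and a partition $\cL=\cL_0\cup\dots\cup\cL_J$ with the properties below. Write $n_j=|\cL_j|$ and $\mu_j=n_j/(q^2+1)$, and let $r_j$ be the counting function of $\cL_j$. Put $b_0=\mu_0$ and, for $j\ge1$,
\[
e_j=\deg S_j,\qquad\nu_j=\nu_{S_j},\qquad\rho_j=q\mu_j/e_j,\qquad b_j=\rho_j\nu_j.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $j\ge1$ and $\ell\in\cL_j$, then $\nu_j(\ell)=1$ and $\nu_i(\ell)=0$ for $i\ne j$. Moreover, $\sqrt\mu\le\rho_1\le\dots\le\rho_J$.
\item $\sum_{\ell\in\cL_0}\nu_F(\ell)\le5\sqrt N\deg F$ for every nonzero form $F$.
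\item The function $u=\sum_{j=0}^J(r_j-b_j)_+$ satisfies $u\le\eps\mu+z$, where $z\ge0$ and $\Av z^{3/2}\ll_\eps\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose the surfaces so as to maximize
\[
\bigl|\{\ell\in\cL:\ \ell\subset S_1\cup\dots\cup S_J\}\bigr|-3e\sqrt N,\qquad\text{where }e=\sum_je_j.
\]
Comparison with the empty family gives $e\le\sqrt N/3$. By maximality, each $S_j$ contains at least $3e_j\sqrt N$ lines of $\cL$ that lie on no other $S_i$. Likewise, any other irreducible surface, of degree $e'$, contains at most $3e'\sqrt N$ lines of $\cL$ that lie on no $S_i$.

For $j\ge1$, let $\cL_j$ consist of the lines of $\cL$ that satisfy the condition in (i), and let $\cL_0$ be the rest. By Lemma~\ref{lem-basic}(c), $n_j\ge3e_j\sqrt N-e_j^2\ge2e_j\sqrt N$. With $\beta_j=e_j/q$ and $\beta=e/q$, it follows that
\begin{equation}\label{eq-rho}
\rho_j\ge\sqrt\mu\ge2\beta.
\end{equation}
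Reordering the surfaces gives (i).

By Lemma~\ref{lem-basic}(c), $S_j$ contains at most $e_je$ lines of $\cL_0$, and any other irreducible surface of degree $e'$ contains at most $3e'\sqrt N+e'e$ of them. So an irreducible form $F$ vanishes on at most $4\sqrt N\deg F$ lines of $\cL_0$. The same lemma and Cauchy--Schwarz give $\sum_{\ell\in\cL_0}(\nu_F(\ell)-1)_+\le\sqrt N\deg F$. This proves (ii) for irreducible forms, and hence for all forms.

For (iii), write $u_j=(r_j-b_j)_+$. We first consider $u_0$. Lemma~\ref{lem-mult} and (ii) give $\Av r_0^{3/2}\le(\mu_0+5\sqrt\mu)^{3/2}\le\mu_0^{3/2}+O(\mu)$. Since $\Av r_0=\mu_0$, the nonnegative function
\[
\psi=r_0^{3/2}-\mu_0^{3/2}-\tfrac32\mu_0^{1/2}(r_0-\mu_0)
\]
has mean $O(\mu)$. Where $u_0\ge\eps\mu/2$, Taylor's formula gives $\psi\ge\frac38u_0^2(\mu_0+u_0)^{-1/2}\gg_\eps u_0^{3/2}$. Thus
\begin{equation}\label{eq-u0}
u_0\le\eps\mu/2+O_\eps(\psi^{2/3}).
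\end{equation}

For $j\ge1$, put $y_j=r_j/\rho_j$, so that $\Av y_j=\beta_j$. By Lemma~\ref{lem-basic}(a),
\[
\delta_j:=\Av\frac{y_j^2}{\nu_j}-\beta_j\ge\Av\frac{(y_j-\nu_j)^2}{\nu_j}\ge0.
\]
Lemma~\ref{lem-hodge} gives $\Av(r_j^2/\nu_j+r_j\nu_j)\le\mu_j^2/\beta_j+\mu_j\beta_j+2\mu_j$. Dividing by $\rho_j$ yields the first of the inequalities
\[
\rho_j\delta_j+\Av y_j\nu_j\le\beta_j^2+2\beta_j,
\qquad
\Av y_i\nu_j\le\beta_i\beta_j\quad(i\ne j).
\]
The second follows from (i) and Lemma~\ref{lem-basic}(b). For $I\subset\{1,\dots,J\}$, let $y_I,\nu_I,\beta_I$ denote the sums over $I$. These inequalities and Cauchy--Schwarz give, respectively,
\[
\Av y_I\nu_I\le\beta_I^2+2\beta_I-\sum_{j\in I}\rho_j\delta_j,
\qquad
\Av\frac{y_I^2}{\nu_I}\le\beta_I+\sum_{j\in I}\delta_j.
\]
The function $\beta_Iy_I^2/\nu_I+y_I\nu_I+\beta_I^2-3\beta_Iy_I$ is nonnegative by the AM--GM inequality, and it is clearly at least $y_I(\nu_I-3\beta)$. Taking its mean and using \eqref{eq-rho}, we obtain
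\begin{equation}\label{eq-key}
\Av\,y_I(\nu_I-3\beta)_++\frac12\sum_{j\in I}\rho_j\delta_j\le2\beta_I.
\end{equation}

We use \eqref{eq-key} twice. With $I=\{j\}$, it gives $\Av(u_j^2/\nu_j)\le\rho_j^2\delta_j\le4\mu_j$. Next, put $I(k)=\{k,\dots,J\}$ and $\rho_0=0$. Since $\nu_{I(j)}\le\nu_{I(k)}$ for $k\le j$, we have
\[
\sum_{j=1}^Jr_j(\nu_{I(j)}-3\beta)_+\le\sum_{k=1}^J(\rho_k-\rho_{k-1})\,y_{I(k)}(\nu_{I(k)}-3\beta)_+.
\]
By \eqref{eq-key}, the right side has mean at most $2\sum_k(\rho_k-\rho_{k-1})\beta_{I(k)}=2\sum_j\rho_j\beta_j\le2\mu$. Hence
\[
Z=\sum_{j=1}^J\Bigl(\frac{u_j^2}{\nu_j}+u_j(\nu_{I(j)}-3\beta)_+\Bigr)
\]
has mean at most $6\mu$.

Fix a point. The indices $j\ge1$ with $\nu_{I(j)}\le3\beta+Z^{1/3}$ form a final segment, so their $\nu_j$ sum to at most $3\beta+Z^{1/3}$. By Cauchy--Schwarz, their $u_j$ sum to at most $\sqrt{3\beta Z}+Z^{2/3}$. The remaining $u_j$ sum to at most $Z^{2/3}$. As $\beta\le\sqrt\mu$, Young's inequality gives
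\[
\sum_{j=1}^Ju_j\le\sqrt{3\beta Z}+2Z^{2/3}\le\eps\mu/2+O_\eps(Z^{2/3}).
\]
Adding \eqref{eq-u0} proves (iii).
\end{proof}

We now count intersecting pairs. Pairs in crowded pencils must be excluded, because a Hermitian surface contains about $q^2$ lines with about $q^{7/2}$ intersecting pairs; see \cite{K,LSW}. A \emph{$w$-light graph} on $\cL$ is a symmetric set $\cG$ of ordered pairs of distinct intersecting lines of $\cL$, such that each line has at most $w$ neighbours in any pencil containing it. For the rest of the section,
\[
1\le w\le\sqrt q,\qquad R=(wq)^{1/3},\qquad\text{so that}\quad w\le R\le\sqrt q.
\]
An irreducible surface $S$ is \emph{$\eps$-wild} for $\cL$ if the following two conditions hold.
\begin{itemize}
\item $S$ has degree less than $q/\eps$ and contains more than $\eps|\cL|$ lines of $\cL$.
\item For some point $g$ with $\nu_S(g)<1/\eps$, the lines of $\cL$ that lie on $S$ and pass through $g$ cannot be covered by $\nu_S(g)$ pencils.
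\end{itemize}
A \emph{flag} is a pair $(g,\ell)$ with $g\in\ell\in\cL$. Given a set $\cB$ of flags, a pair of lines $\ell,\ell'$ meeting at $g$ is \emph{$\cB$-bad} if both $(g,\ell)$ and $(g,\ell')$ belong to $\cB$.

\begin{proposition}\label{prop-points}
Let $0<\eps\le\frac14$ and $q\ge1/\eps$. Let $\cG$ be a $w$-light graph on a set $\cL$ of $N\ge\eps^{-2}(q^2+1)$ lines. There is a set $\cB$ of $O_\eps(Nq/R)$ flags such that at most
\[
(2+O(\eps))\frac{N^2}q+O_\eps(NqR)
\]
pairs of $\cG$ are not $\cB$-bad. If $\cL$ has no $\eps$-wild surface, the constant $2$ may be replaced by $1$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop-model}, and let $r=\sum_jr_j$. We have $\rho_ie_i\le n_i/q$ and $q\sqrt N\le\eps N$. Lemma~\ref{lem-basic}(b), with properties (i) and (ii), therefore gives, for distinct $i,j\ge1$,
\begin{equation}\label{eq-bezout}
\sum_gr_jb_i\le\frac{n_in_j}q,\qquad
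\sum_gr_0b_i\le\frac{n_i(n_0+5\eps N)}q,\qquad
\sum_gr_i\rho_i(\nu_i-1)\le\frac{n_i^2}q.
\end{equation}
Also $\sum_gr_jb_0\le(1+\eps)n_jn_0/q$ for every $j\ge0$.

For each point $g$ and each $j\ge0$, choose $\min\{r_j(g),\lceil b_j(g)\rceil\}$ lines of $\cL_j$ through $g$, and call them \emph{regular at $g$}. At most $u(g)$ lines through $g$ are not regular there. For $j\ge1$ we have $\lceil b_j\rceil\le(1+\eps)b_j$, because $\rho_j\ge1/\eps$.

Consider a pair of $\cG$ whose lines meet at $g$, and name its lines $\ell\in\cL_j$ and $\ell'\in\cL_i$ so that $j\le i$. We distinguish four types.

\textbf{Type 1: $i=j\ge1$ and $\nu_i(g)=1$.}
All lines on $S_i$ through $g$ lie in the tangent plane, and hence in one pencil. There are at most $N(q+1)w\ll NqR$ such pairs.

\textbf{Type 2: $j<i$ and $\ell'$ is regular at $g$.}
By \eqref{eq-bezout}, the number of such pairs is at most
\[
2\sum_{j<i}\sum_gr_j\lceil b_i\rceil\le\frac2q\sum_{j<i}n_in_j+O(\eps N^2/q).
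\]

\textbf{Type 3: $i=j$, both lines are regular at $g$, and the pair is not of Type 1.}
The class $i=0$ contributes at most $\sum_gr_0(b_0+1)\le(1+\eps)n_0^2/q+O(Nq)$. For $i\ge1$ we have $\nu_i(g)\ge2$, and the point $g$ contributes at most $(1+\eps)r_i\rho_i\nu_i$. Since $\nu_i\le2(\nu_i-1)$ at such points, \eqref{eq-bezout} bounds the contribution of $\cL_i$ by $2(1+\eps)n_i^2/q$.

We claim that, if $S_i$ is not $\eps$-wild, this contribution is at most
\begin{equation}\label{eq-tame}
n_i^2/q+O(\eps n_iN/q+n_iqw).
\end{equation}
This is clear if $n_i\le\eps N$. If $e_i\ge q/\eps$, it follows from $\sum_gr_i\rho_i\nu_i\le n_i\rho_i(e_i+q)\le(1+\eps)n_i^2/q$. In the remaining case, the second condition in the definition of wildness fails. At a point with $\nu_i\ge1/\eps$, we use $\nu_i\le(1+2\eps)(\nu_i-1)$. At a point with $\nu_i<1/\eps$, let $a$ be the number of regular lines of $\cL_i$. They split into at most $\nu_i$ parts, each contained in a pencil. At most $wr_i$ pairs of $\cG$ lie within the parts, and at most
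\[
a^2(1-1/\nu_i)\le(1+\eps)r_i\rho_i(\nu_i-1)
\]
pairs join different parts. Now \eqref{eq-bezout} gives \eqref{eq-tame}.

Since $\sum_in_i=N$, Types 1--3 together satisfy both of the asserted bounds.

\textbf{Type 4: all other pairs.}
After exchanging the names of the lines if necessary when $i=j$, we may assume that $\ell'$ is not regular at $g$. Let $k$ be the largest index with $g\in S_k$, and put $b^-(g)=\sum_sb_s(g)-\rho_k$. If $g$ is on none of the surfaces, put $b^-(g)=b_0$. On $S_t$ we have $b^-\le\sum_{s\ne t}b_s+\rho_t(\nu_t-1)$. So \eqref{eq-bezout} and the estimate following it give
\begin{equation}\label{eq-bminus}
\sum_gr(g)\bigl(\mu+b^-(g)\bigr)\ll N^2/q.
\end{equation}

Let $A(g)$ be the set of lines of $\cL$ through $g$, with the regular lines of $\cL_k$ removed if $\nu_k(g)=1$. Both $\ell$ and $\ell'$ belong to $A(g)$. Indeed, $\ell'$ is not regular, and if $\ell$ had been removed, then $i=j=k$ and the pair would be of Type 1. Moreover,
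\[
|A(g)|\le u(g)+2b^-(g),
\]
where for $\nu_k(g)\ge2$ we use $\rho_k\le b^-(g)$.

At a point with $z\le\eps(\mu+b^-)$, there are at most $2ur\le4\eps r(\mu+b^-)$ pairs of Type 4. By \eqref{eq-bminus}, these points contribute $O(\eps N^2/q)$. At every other point, $|A(g)|\le4z(g)/\eps$. Recall that $\sum_gz^{3/2}\ll_\eps Nq$. Among these other points, those with $z\le R^2$ contribute at most
\[
\sum|A(g)|^2\ll_\eps R\sum_gz^{3/2}\ll_\eps NqR.
\]
For those with $z>R^2$, put all flags $(g,\ell)$ with $\ell\in A(g)$ into $\cB$. Then the remaining pairs are $\cB$-bad, and $|\cB|\ll_\eps R^{-1}\sum_gz^{3/2}\ll_\eps Nq/R$.
\end{proof}

A set of lines is also a set of lines in the dual projective space, whose points are the planes of $\PP^3$. This identification preserves intersecting pairs and pencils. Applying Proposition~\ref{prop-points} in both spaces allows us to count the bad pairs as well.

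\begin{proposition}\label{prop-pairs}
Let $q$ be sufficiently large, and let $\cG$ be a $w$-light graph on a set $\cL$ of $N$ lines.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $|\cG|\ll N^2/q+NqR+q^{11/3}$.
\item Assume the hypotheses of Proposition~\ref{prop-points}, and assume that $\cL$ has no $\eps$-wild surface in $\PP^3$ or in the dual space. Then
\[
|\cG|\le(2+O(\eps))\frac{N^2}q+O_\eps(NqR+q^{11/3}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f(M)$ be the largest size of a $w$-light graph on at most $M$ lines. Under the hypotheses of Proposition~\ref{prop-points}, let $\cB$ and $\cB^*$ be the sets of flags obtained in the two spaces. Let $k(\ell)$ be the number of these flags that involve $\ell$, and put $T=\sum_\ell k(\ell)\ll_\eps Nq/R$.

A point on $\ell$ and a plane through $\ell$ determine one pencil. Hence at most $wk(\ell)^2$ neighbours of $\ell$ form with it a pair that is both $\cB$-bad and $\cB^*$-bad. For any $M>0$, at most $M$ lines have $k(\ell)>T/M$. So the number of pairs that are bad in both senses is at most $2wT^2/M+f(M)$. Since $wq=R^3$, we obtain
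\begin{equation}\label{eq-step}
|\cG|\le(\kappa+O(\eps))\frac{N^2}q+O_\eps\Bigl(NqR+\frac{N^2qR}M\Bigr)+f(M).
\end{equation}
Here $\kappa=4$ in general, and $\kappa=2$ under the hypothesis of (b).

For (a), take $\eps=\frac14$ and $N_0=16(q^2+1)$. A graph on fewer than $N_0$ lines can be padded with isolated lines. So \eqref{eq-step}, with $M=q^{11/6}$, $f(M)\le M^2$ and $R\le\sqrt q$, gives $f(N_0)\ll q^{11/3}$. For $N\ge N_0$, the choice $M=N/4$ gives $f(N)\le O(N^2/q+NqR)+f(N/4)$. Iterating proves (a). For (b), take $M=\eps N$ in \eqref{eq-step} and apply (a) to $f(M)$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}\label{main}

We first set up the Elekes--Sharir correspondence in a way that works for every $q$. A non-degenerate binary form is isometric to the norm $Q(x)=x\bar x$ of a quadratic algebra $\K$ over $\F_q$. Either $\K=\F_{q^2}$ and $\bar x=x^q$, or $\K=\F_q\times\F_q$ and conjugation exchanges the coordinates. In both cases the elements of norm one form a cyclic group, and $\lambda-1$ is invertible for every $\lambda\ne1$ in this group. Let $G$ be the group of rigid motions $x\mapsto\lambda x+c$ with $Q(\lambda)=1$.

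Regard $\PP^3(\F_q)$ as the projectivization of the $\F_q$-space $\K^2$. By Hilbert's Theorem 90, which is immediate in the split case, we may identify $G$ with the set of points $[a:b]$ with $Q(a)\ne0$. The point $[a:b]$ is the motion $x\mapsto(ax+b)/\bar a$. For $x,x'\in\K$, let $\ell_{x,x'}$ be the projectivized graph of the $\F_q$-linear map
\[
M_{x,x'}(a)=\bar ax'-ax.
\]
A motion $g$ lies on $\ell_{x,x'}$ if and only if $gx=x'$. We shall use three further facts.

\begin{enumerate}[label=(L\arabic*)]
\item The map $(x,x')\mapsto M_{x,x'}$ is a linear isomorphism from $\K^2$ to $\operatorname{End}_{\F_q}(\K)$. Indeed, if $M_{x,x'}=0$, then $a=1$ gives $x=x'$, and any $a\notin\F_q$ gives $x=0$. In particular, the lines $\ell_{x,x'}$ are distinct.
\item If $M_0$ has rank one, then the graphs in the pencil spanned by the graphs of $M$ and $M+M_0$ are exactly those of $M+tM_0$ with $t\in\F_q$. Indeed, the graph of $M'$ is in this pencil if and only if $M'-M$ vanishes on $\ker M_0$ and takes values in $\operatorname{im}M_0$.
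\item Composition in $G$ is given by the bilinear formula $[a_1:b_1][a_2:b_2]=[a_1a_2:a_1b_2+b_1\bar a_2]$. So the action $g\mapsto\gamma'g\gamma^{-1}$ of $G\times G$ extends to a projective action on $\PP^3$ and on its dual. The element $(\gamma,\gamma')$ sends $\ell_{x,x'}$ to $\ell_{\gamma x,\gamma'x'}$.
\end{enumerate}

For $A\subset\K$, put $\cL(A)=\{\ell_{x,x'}:x,x'\in A\}$. The next lemma combines Cauchy--Schwarz with the usual second moment estimate for points and lines; compare \cite{V}.

\begin{lemma}\label{lem-energy}
Let $A\subset\K$ with $|A|>6q$. There is a $(2|A|/q)$-light graph $\cG(A)$ on $\cL(A)$, all of whose pairs meet at points of $G$, such that
\[
\bigl(|\Delta_Q(A)|-1\bigr)\,|\cG(A)|\ge\bigl(|A|^2-6q|A|\bigr)^2.
\]
\end{lemma}

\begin{proof}
Call $(x,y)\in A^2$ \emph{light} if $Q(x-y)\ne0$ and the affine line through $x$ and $y$ contains at most $2|A|/q$ points of $A$. At most $2q|A|$ pairs have $Q(x-y)=0$. Summing over all affine lines $L\subset\K$, we have
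\[
\sum_L\bigl(|A\cap L|-|A|/q\bigr)^2=q|A|-|A|^2/q.
\]
So the lines with more than $2|A|/q$ points contain at most $4q|A|$ pairs. Thus all but at most $6q|A|$ pairs are light.

Let $\cG(A)$ consist of the pairs $(\ell_{x,x'},\ell_{y,y'})$ for which $(x,y)$ and $(x',y')$ are light and $Q(x-y)=Q(x'-y')$. These two lines meet at the motion that sends $(x,y)$ to $(x',y')$. By (L1) and (L2), a line $\ell_{v,v'}$ of their pencil has $(v,v')=(x,x')+t(y-x,y'-x')$ for some $t\in\F_q$. At most $2|A|/q$ values of $t$ give $v\in A$, so the graph is $(2|A|/q)$-light. The inequality is Cauchy--Schwarz applied to the light pairs.
\end{proof}

It remains to deal with wild surfaces. For a surface $S$ in $\PP^3$ or in the dual space, put
\[
\Gamma=\{\gamma\in G:(\gamma,1)S=S\},\qquad\Gamma'=\{\gamma\in G:(1,\gamma)S=S\}.
\]
Call a subgroup of $G$ \emph{thin} if all but at most $q$ points of $\K$ have a stabilizer of order at most $2q^{1/5}$ in it.

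\begin{lemma}\label{lem-thin}
Let $q\ge\eps^{-12}$. If $S$ is $\eps$-wild for $\cL(E)$, in either space, then $\Gamma$ or $\Gamma'$ is thin.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is not thin. Let $V\subset\K$ be its subgroup of translations, and let $\Lambda$ be its group of multipliers $\lambda$. Then $\lambda V=V$ for $\lambda\in\Lambda$. Point stabilizers embed in $\Lambda$, so $|\Lambda|>2q^{1/5}$.

Choose an element of $\Gamma$ whose multiplier generates $\Lambda$, and let $o$ be its fixed point. Every element of $\Gamma$ has the form $o+x\mapsto o+\lambda x+c$ with $\lambda\in\Lambda$ and $c\in V$. If $\lambda\ne1$, multiplication by $1-\lambda$ is a bijection of $V$, so the fixed point of this element lies in $o+V$. Thus all points with a nontrivial stabilizer lie in $o+V$, and $|V|>q$.

The scalars $t\in\F_q$ with $tV\subset V$ form a subfield. It contains $\lambda+\lambda^{-1}=\lambda+\bar\lambda$ for each $\lambda\in\Lambda$, and each such value arises at most twice. The subfield therefore has more than $q^{1/5}$ elements, so $\F_q$ has degree at most $4$ over it.

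Suppose that $\Gamma'$ is not thin either, and let $V'$ be its subgroup of translations. Then $V\times V'\subset\K^2$ has more than $q^2$ elements. It is a vector space over the intersection $\F_0$ of the two subfields, and $|\F_0|\ge q^{1/12}\ge1/\eps$.

Let $g$ be a point of the space containing $S$, with $\nu_S(g)<1/\eps$, and let $\ell_{x,x'}\subset S$ pass through $g$. The condition that the graph of $M$ pass through $g$ prescribes $M(a)$ for a fixed $a\ne0$. In the dual case it prescribes $\xi\circ M$ for a fixed nonzero linear functional $\xi$. In both cases it defines a coset of a two-dimensional space of maps whose nonzero elements have rank one. By (L1) and $|V\times V'|>q^2$, this space contains $M_{v,v'}$ for some nonzero $(v,v')\in V\times V'$.

By (L2) and (L3), the lines $\ell_{x+tv,\,x'+tv'}$ with $t\in\F_0$ lie on $S$, pass through $g$, and belong to one pencil. In the projective plane of lines through $g$, this pencil is a line, and the tangent cone of $S$ is a curve of degree $\nu_S(g)$. They share more than $\nu_S(g)$ points, so the pencil is a component of the curve. There are at most $\nu_S(g)$ components, and $\ell_{x,x'}$ was arbitrary. Hence $S$ is not $\eps$-wild.
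\end{proof}

A wild surface now gives a large subset of $E$ in which the lines rarely form large bunches through a point. The selection is the dependent random choice argument; see \cite{FS}.

\begin{lemma}\label{lem-wild}
Let $0<\eps\le\frac14$, $q\ge\eps^{-12}$ and $|E|\ge2q/\eps$. Suppose that $\cL(E)$ has an $\eps$-wild surface in either space. Then there are $A\subset E$, $\cM\subset\cL(A)$ and $\Gamma\subset G$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|A|\ge\eps|E|/3$ and $|\cL(A)\setminus\cM|\le\eps|A|^2$;
\item every $g\in G\setminus\Gamma$ lies on $O_\eps(q^2/|E|)$ lines of $\cM$;
\item at most $2q^{1/5}|A|^3$ ordered pairs of lines of $\cL(A)$ meet at points of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the surface. By Lemma~\ref{lem-thin}, one of its two groups is thin. We treat the case of $\Gamma$; for $\Gamma'$, exchange the subscripts in the definition of a partner below.

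Let $E_0$ be the set of points of $E$ whose stabilizer in $\Gamma$ has order at most $2q^{1/5}$. Call $x'\in E$ a \emph{partner} of $x\in E_0$ if $\ell_{x,x'}\subset S$. There are at least $\eps|E|^2-q|E|\ge\eps|E|^2/2$ such pairs. Call $(x,y)\in E_0^2$ \emph{linked} if $x$ and $y$ have at least $\eps^3|E|/8$ common partners.

Choose $x'\in E$ uniformly at random. Let $A$ be the set of $x\in E_0$ having $x'$ as a partner, and let $U$ be the number of pairs in $A^2$ that are not linked. The expectation of $|A|^2$ is at least $\eps^2|E|^2/4$, and that of $U$ is at most $\eps^3|E|^2/8$. So some $x'$ gives $|A|^2-U/\eps\ge\eps^2|E|^2/8$. Then (a) holds with $\cM=\{\ell_{x,y}:(x,y)\in A^2\text{ is linked}\}$.

Let $g\in G\setminus\Gamma$. The lines of $\cM$ through $g$ come from linked pairs $(x,gx)$. For each common partner $y$ of $x$ and $gx$, the line $\ell_{gx,y}$ lies on both $S$ and $(g,1)S$. These are distinct irreducible surfaces, so they share at most $(q/\eps)^2$ lines. Hence there are at most $8\eps^{-5}q^2/|E|$ such $x$, which proves (b).

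A pair counted in (c) has the form $(\ell_{x,\gamma x},\ell_{y,\gamma y})$ with $\gamma\in\Gamma$. Once $x,y,\gamma x\in A$ have been chosen, there are at most $2q^{1/5}$ choices of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We choose $\eps$ small in terms of $\alpha$, then $C$ large in terms of $\eps$, and finally $q_\alpha$ large in terms of both. Put $C_\alpha=3C$. By Lemma~\ref{lem-plane}, and after passing to a subset, we may assume that $E\subset\K$ and $|E|=\lceil Cq^{6/5}\rceil$.

We shall find $A\subset E$ with $|A|\ge\eps|E|/3$ such that, with $N=|A|^2$,
\begin{equation}\label{eq-goal}
|\cG(A)|\le(2+O(\eps))\frac{N^2}q.
\end{equation}
Lemma~\ref{lem-energy} then gives
\[
|\Delta_Q(E)|-1\ge\frac{(1-6q/|A|)^2}{2+O(\eps)}\,q>\alpha q,
\]
which proves the theorem.

For any $A\subset E$ with $|A|\ge\eps|E|/3$, put $w=2|A|/q$, so that $R=(2|A|)^{1/3}$. Since $q$ is large, $1\le w\le\sqrt q$ and the hypotheses of Proposition~\ref{prop-points} hold. Moreover,
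\begin{equation}\label{eq-errors}
\frac{NqR}{N^2/q}\ll\frac{q^2}{|A|^{5/3}}\ll_\eps C^{-5/3},
\qquad
\frac{q^{11/3}}{N^2/q}\ll_\eps q^{-2/15}.
\end{equation}
So every term $O_\eps(NqR+q^{11/3})$ below is at most $\eps N^2/q$.

\textbf{Case 1: $\cL(E)$ has no $\eps$-wild surface in either space.}

Take $A=E$. Proposition~\ref{prop-pairs}(b) and \eqref{eq-errors} give \eqref{eq-goal}.

\textbf{Case 2: $\cL(E)$ has an $\eps$-wild surface in one of the spaces.}

Take $A$, $\cM$ and $\Gamma$ from Lemma~\ref{lem-wild}. Apply Proposition~\ref{prop-points} to $\cG(A)$ in $\PP^3$, with the constant $2$. It remains to show that there are $O(\eps N^2/q)$ pairs that are $\cB$-bad.

By Proposition~\ref{prop-pairs}(a), the pairs of $\cG(A)$ with both lines outside $\cM$ number $O(\eps^2N^2/q+NqR+q^{11/3})$. By Lemma~\ref{lem-wild}(c), the number of pairs meeting at points of $\Gamma$ is at most
\[
2q^{1/5}|A|^3=\frac{2q^{6/5}}{|A|}\cdot\frac{N^2}q\ll_\eps C^{-1}\frac{N^2}q.
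\]
Every other $\cB$-bad pair is determined, up to order, by a flag $(g,\ell)\in\cB$ with $g\in G\setminus\Gamma$ and a line of $\cM$ through $g$. By Lemma~\ref{lem-wild}(b), the number of these pairs is
\[
\ll_\eps\frac{Nq}R\cdot\frac{q^2}{|E|}\ll\frac{q^4}{|A|^{10/3}}\cdot\frac{N^2}q\ll_\eps C^{-10/3}\frac{N^2}q.
\]
As $C$ is large in terms of $\eps$, all three contributions are $O(\eps N^2/q)$. This proves \eqref{eq-goal} and the theorem.
\end{proof}

\section{Proof of Theorem~\ref{sharpthm}}\label{sharp}

Write $(\F_q^{2m},Q)$ as the orthogonal sum of $m-1$ hyperbolic planes and a plane $\K$ with its norm form. The Witt index is $m-1$ if $\K$ is a field, and $m$ otherwise. The sum of the hyperbolic planes contains a subspace $W$ of dimension $m-1$ on which $Q$ vanishes. Since $2k+1$ is odd, $\K=\K_0\otimes_{\F_p}\F_q$, where $\K_0$ is $\F_{p^2}$ or $\F_p\times\F_p$, respectively. Choose $\tau$ with $\F_q=\F_p(\tau)$, and put
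\[
E=\{f(\tau):\ f\in\K_0[T],\ \deg f\le k\}+W.
\]
Then $|E|=p^{2k+2}q^{m-1}=q^{m+\frac1{2k+1}}$. The set $E$ is an additive group, so every distance has the form $(f\bar f)(\tau)$, where the bar acts on the coefficients. It is therefore enough to count the polynomials $f\bar f$ among the $q$ polynomials in $\F_p[T]$ of degree at most $2k$.

All but $O_k(q/p)$ of these $q$ polynomials are squarefree of degree exactly $2k$. There are $(1+O_d(1/p))p^d/d$ monic irreducible polynomials of degree $d$. Hence the proportion of squarefree polynomials with $a_d$ irreducible factors of degree $d$, for each $d$, is
\[
\prod_d\frac1{d^{a_d}\,a_d!}+O_k(1/p).
\]
The main term is the proportion of permutations of $2k$ objects with the corresponding cycle type.

Suppose that $\K_0=\F_{p^2}$. An irreducible polynomial of odd degree over $\F_p$ stays irreducible over $\K_0$, so it divides $f\bar f$ to an even power. Thus a squarefree $f\bar f$ has only irreducible factors of even degree. The proportion of permutations with only even cycles is the coefficient of $X^{2k}$ in $\exp\bigl(\sum_{d\ge1}X^{2d}/(2d)\bigr)=(1-X^2)^{-1/2}$, which is $\binom{2k}k4^{-k}$.

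Suppose that $\K_0=\F_p\times\F_p$. If $f\bar f$ has degree $2k$, it is a product of two polynomials of degree $k$ over $\F_p$. So the corresponding permutations have an invariant set of size $k$. For $k=1$ their proportion is $\frac12$. For $k=2$ the possible cycle types are $(1,1,1,1)$, $(2,1,1)$ and $(2,2)$, with total proportion $\frac{1+6+3}{24}=\frac5{12}$. \qed

\end{document}
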